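\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\hs}{\hat\sigma}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Spherical means of harmonically bounded functions]
{The one-sphere problem for harmonically bounded functions:
the critical dimension is four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a continuous function on a bounded domain $D\subset\R^d$, with
$|f|$ dominated by a harmonic function. Suppose that at every point $f$ equals
its mean over a single sphere centred at that point. We prove that $f$ is
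harmonic if $d\ge4$. Nothing is assumed about $\partial D$, or about the way
the radius depends on the centre. For $d=3$ we construct a smooth
counterexample in a $C^1$ domain.

The theorem of Hansen and Nadirashvili on means over balls, which holds in all
dimensions, is therefore valid for spheres exactly when $d\ge4$. The proof
rests on a Hopf type estimate and a scale invariant minorization for the
resolvent of the walk on spheres.
\end{abstract}
\maketitle

\section{Introduction}

Let $D\subset\R^d$ be a bounded domain and let $\rho(x):=\dist(x,D^c)$. Denote
by $\sigma_{x,r}$ the uniform probability measure on the sphere with centre
$x$ and radius $r$. We study locally bounded Borel functions $f:D\to\R$ that
satisfy the following.

\begin{quote}
\textbf{One-sphere condition:} for every $x\in D$ there is a number
$r(x)\in(0,\rho(x))$ such that
\begin{equation}\label{one}
f(x)=\sigma_{x,r(x)}(f).
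\end{equation}
\end{quote}

The question is whether such a function must be harmonic. We work under the
hypotheses of the theorem of Hansen and Nadirashvili \cite{HN1} on means over
balls:
\begin{itemize}
\item[A1)] $f$ is \emph{harmonically bounded}, i.e. $|f|\le h$ for some
positive harmonic function $h$ on $D$;
\item[A2)] either $f$ is continuous, or $r(\cdot)$ is Borel and bounded away
from zero on compact subsets of $D$.
\end{itemize}

Our main result, Theorem \ref{main}, says that \eqref{one}, A1) and A2) imply
harmonicity when $d\ge4$. Theorem \ref{counter} shows that this is false for
$d=3$, even if $f$ is smooth and $D$ is of class $C^1$. For $d\le2$ there are
already bounded counterexamples, see \cite{HN2,HNi}. Hence:
\begin{quote}
\emph{the one-sphere condition characterizes harmonic functions among
continuous, harmonically bounded functions, in every bounded domain of $\R^d$,
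if and only if $d\ge4$.}
\end{quote}

A related idea appears in the work of Klimsiak and Komorowski \cite{KK}. They derive
Hopf lemmas for L\'evy type operators from a minorization of the resolvent,
with no barriers and no regularity of the coefficients. They also relate such
lemmas to ergodicity of a Doob transform. Equation \eqref{one} reads $Af=0$ for
an operator of this type, whose jump measure is spread over one sphere. The
associated process is a walk on spheres. It can avoid open sets altogether
(Section \ref{avoid}), so the hypothesis of \cite{KK} is not available. We prove
a substitute: the resolvents of two walks started near the same point have a
\emph{common} minorant, whose mass is bounded below independently of the scale,
of $D$ and of $r(\cdot)$. This forces two walks driven by the same Doob
transformed Brownian path to produce the same limit of $f/h$.

The role of the dimension has the following informal explanation. When $h$ is
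unbounded, the transformed path may be forced to converge to one boundary
point. A ball that almost touches this point can hold the path over many
scales. Two walks may then take turns and never move at the same scale. Suppose
that the directions to the centres of such balls fill a cap of radius $\theta$.
Then $D$ has a reentrant wedge of angle $\theta$, and the path leaves each of
these balls at a rate of order $\theta$ per scale. The rate at which a walk
finds one of the centres is the capacity of a thin cone. It equals
$\theta^{d-3}$ for $d\ge4$ and $1/\log(1/\theta)$ for $d=3$. Only in the latter
case can it be much larger than $\theta$.

We turn to earlier work; a survey is given in \cite{Ku}. For bounded functions
on the disc the problem, for circles as well as for discs, was posed by
Littlewood \cite{Li}. For means over balls, partial results were obtained by
Akcoglu and Sharpe \cite{AS}, Baxter \cite{Ba} and Heath \cite{He}. Veech
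\cite{Ve} treated harmonically bounded functions in Lipschitz domains. Hansen
and Nadirashvili \cite{HN1} then proved that the mean value property on one
ball, with A1) and A2), implies harmonicity in every bounded domain and every
dimension. For circles they found a bounded counterexample \cite{HN2}, see also
\cite{Ha,HN4}. For spheres in dimension $d\ge3$, the positive results in the
literature require a Lipschitz radius \cite{He} or control of $f$ at the
boundary \cite{BD}. The general problem is recorded as unsolved in
\cite[Section 1]{HNi} and in \cite{De}. Our subject is the full class A1).
Theorem \ref{main} includes bounded functions when $d\ge4$, while the function
in Theorem \ref{counter} is unbounded.

Several devices are borrowed. The probabilistic approach goes back to
\cite{Ba,He,Ve}, and the transfinite continuation of the walk is a pathwise
form of the transfinite sweeping of \cite{HN1}. Second moment estimates for
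families of spheres are familiar from \cite{KW,Mi}. Passing from a maximal
function bound to $L\log L$ by Stein's theorem \cite{St} follows M\"uller
\cite{Mu}. The use of alternating signs in Section \ref{sec6} comes from an
example of Littlewood, see \cite{Hu}.

The paper is organized as follows. Section \ref{sec2} introduces the walk. In
Section \ref{sec3} we state the main result and deduce it from two estimates,
which are proved in Sections \ref{sec4} and \ref{sec5}. Section \ref{sec6}
contains the three-dimensional example. Some comments on the hypotheses are
collected in the supplement.

\section{Preliminaries}\label{sec2}

\subsection{Basic notation}
From now on $d\ge3$. Positive constants $c,C$ depend only on $d$, and $c_K,C_K$
also on $K$. They may change from line to line. Let
$\Gamma(x)=\gamma_d|x|^{2-d}$ and $G(x,y)$ be the Green functions of
$\frac12\Delta$ in $\R^d$ and in $D$. The potentials of a measure $\la$ are
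$\Gamma\la$ and $G\la$. We write $\langle\phi,\psi\rangle=\int\phi\psi\,dy$,
denote by $M$ the centred Hardy--Littlewood maximal operator, and identify an
absolutely continuous measure with its density.

An open ball $b$ has centre $x_b$, radius $r_b$ and normalized surface measure
$\sigma_b$. The concentric ball of radius $tr_b$ is $tb$. Put
\begin{gather*}
g_b(y):=\Gamma(y-x_b)-\Gamma\sigma_b(y)
=\gamma_d\big(|y-x_b|^{2-d}-r_b^{2-d}\big)^+,\\
m_b:=\int g_b\,dy=\frac{r_b^2}{d},\qquad \hs_b:=m_b\sigma_b .
\end{gather*}
We always have $\sigma_b(B(y,t))\le C(t/r_b)^{d-1}$. The reverse inequality,
with another constant, holds if $y\in\partial b$ and $t\le r_b$.

\subsection{Classical estimates}
For the potential theory used below see \cite{Do}. If $v\ge0$ is superharmonic
in $b$ and $v\ge m$ on $\frac12b$, then the classical Hopf lemma gives
\begin{equation}\label{hopf}
v(y)\ge c\,m\,\dist(y,\partial b)/r_b,\qquad y\in b.
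\end{equation}
For $z\in D$, $s=\rho(z)$ and $K\ge2$ let $Z_K(z)$ be the component of
$\{w\in B(z,Ks):\rho(w)>s/K\}$ containing $z$. Its points are joined by Harnack
chains of length at most $C_K$. Therefore the values on $\overline{Z_K(z)}$ of
a positive harmonic function on $D\cap B(z,2Ks)$ are comparable, with constant
$C_K$, and
\begin{equation}\label{Glow}
G(w,w')\ge c_Ks^{2-d},\qquad w,w'\in\overline{Z_K(z)}.
\end{equation}
We also note that
\begin{equation}\label{seg}
\text{if }w\in\bar b\subset D,\text{ then }\rho\ge\rho(w)/2
\text{ on the segment }[w,x_b].
\end{equation}
Indeed, at distance $a$ from $w$ we have $\rho\ge\max\{a,\rho(w)-a\}$.

\subsection{The walk on spheres and its resolvent}
We may assume that $r(\cdot)$ is Borel. For continuous $f$, the set of $x$ at
which \eqref{one} holds with some radius in $[1/n,\rho(x)-1/n]$ is compact, and
the least such radius is lower semicontinuous on it. We use this radius for the
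least possible $n$.

Let $W$ be Brownian motion killed on leaving $D$, with lifetime $\tau$. Define
stopping times $T_\al$, indexed by countable ordinals, as follows. Let $T_0=0$.
If $T_\al<\tau$, put
\[
X_\al:=W_{T_\al},\qquad b_\al:=B(X_\al,r(X_\al)),\qquad
T_{\al+1}:=\tau\wedge\inf\{t>T_\al:W_t\notin b_\al\}.
\]
If $T_\al=\tau$, put $T_{\al+1}=\tau$. At a limit ordinal take the supremum of
the earlier times. Any statement about $X_\al$ or $b_\al$ includes the
requirement $T_\al<\tau$.

Let $\la$ be a finite initial measure. The numbers $\E_\la e^{-T_\al}$ do not
increase, and they decrease strictly from $\al$ to $\al+1$ as long as
$P_\la(T_\al<\tau)>0$. Hence $T_\gamma=\tau$ a.s. for some countable $\gamma$,
and the intervals $[T_\al,T_{\al+1})$, $\al<\gamma$, partition $[0,\tau)$. All
sums over $\al$ may thus be truncated at a countable ordinal. The truncated
quantities are Borel functions of the starting point, so the strong Markov
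property applies to them.

We regard the \emph{resolvent} of the walk as the measure on balls
\[
\mu_\la:=\E_\la\sum_\al\delta_{b_\al}.
\]
Splitting the occupation time of $W$ into steps gives
\begin{equation}\label{dec}
u_\la:=\int g_b\,\mu_\la(db)=G\la\ \text{ a.e. in }D,
\qquad u_\la\le G\la\ \text{ everywhere in }D.
\end{equation}
The inequality follows from the equality, because $u_\la$ is lower
semicontinuous and $G\la$ is superharmonic. Outside $D$ we have $u_\la=0$.

\subsection{Doob transforms}
Let $\Phi$ be a positive harmonic function on $D$, or $\Phi=G(\cdot,y)$. Let
$P^\Phi_x$ be the law of the $\Phi$-process, and
$Q^\Phi_\la:=\int\Phi(x)P_x^\Phi\,\la(dx)$. For a stopping time $T$ and
$\Lambda\in\mathcal F_T$,
\begin{equation}\label{doob}
Q^\Phi_\la(\Lambda,\,T<\tau)=\E_\la\big[\Phi(W_T);\,\Lambda,\,T<\tau\big].
\end{equation}
The walk is defined pathwise, so it makes sense under these measures too. Call
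the step $\al$ \emph{final} if $T_\al<\tau=T_{\al+1}$. If $\Phi$ is harmonic,
there is a.s. no final step. If $\Phi=G(\cdot,y)$, then
$\Phi(x_b)-\sigma_b(\Phi)=g_b(y)$. So for any Borel family $\mathfrak F$ of
balls,
\begin{equation}\label{final}
Q^\Phi_\la(\text{there is a final step, and its ball is in }\mathfrak F)
=\int_{\mathfrak F}g_b(y)\,\mu_\la(db).
\end{equation}

\section{The main result -- a converse mean value theorem}\label{sec3}

\begin{theorem}\label{main}
Let $D\subset\R^d$ be a bounded domain, $d\ge4$. If $f$ satisfies the
one-sphere condition and hypotheses {\rm A1), A2)}, then $f$ is harmonic.
\end{theorem}

The proof uses two estimates, which concern the walk alone. Their constants do
not depend on $D$ or on $r(\cdot)$. The first says that a fixed fraction of the
Green function at $y$ comes from balls of size $O(\rho(y))$.

\begin{proposition}[Hopf type estimate]\label{prophopf}
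Let $d\ge4$. There are $K_0\ge4$ and $c_0,C_0>0$, depending only on $d$, with
the following property. Let $y\in D$ and $R_0\ge2K_0\rho(y)$. Let $\la$ be a
finite measure on $D\setminus B(y,4R_0)$ such that $v=G\la$ is bounded. Then
\begin{equation}\label{eqhopf}
v(y)-\int_{\{|x_b-y|\ge K_0\rho(y)\}}g_b(y)\,\mu_\la(db)\ge c_0v(y)
-\frac{\iota\,C_0\,\rho(y)\|v\|_\infty}{R_0\log\big(R_0/(K_0\rho(y))\big)}.
\end{equation}
Here $\iota=1$ if $y$ is on the boundary of an open ball of radius $R_0$
contained in $D$, and $\iota=0$ otherwise.
\end{proposition}

By \eqref{dec}, for a.e. $y$ the left side of \eqref{eqhopf} is the integral of
$g_b(y)$ over the remaining balls, those with $|x_b-y|<K_0\rho(y)$.

\begin{theorem}[Minorization]\label{minor}
Let $d\ge4$ and $K\ge2$. There are $K'\ge2$ and $\eta>0$, depending only on $d$
and $K$, with the following property. Let $z\in D$ and $s=\rho(z)$. Let
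$\la_1,\la_2$ be measures on $Z_K(z)$ such that $\la_i(D)\ge1/K$ and
$G\la_i\le Ks^{2-d}$. Then the measures
$\int_{\{r_b\le K's\}}\hs_b\,\mu_{\la_i}(db)$, $i=1,2$, have a common minorant
carried by $Z_{K'}(z)$, of mass at least $\eta s^2$.
\end{theorem}

We first prove Theorem \ref{main} assuming these two results.

\subsection{Two walks on one path}
Fix $x_0\in D$ and $\varrho\in(0,\rho(x_0))$. Under $P^h_{x_0}$ consider two
walks driven by the same path. The first is the one defined above. The second
uses $B(x_0,\varrho)$ as its initial ball and afterwards follows $r(\cdot)$.

For either walk there is a bounded martingale
$(Y_\al,\mathcal F_{T_\al})_{\al\ge1}$ that equals $(f/h)(X_\al)$ on
$\{T_\al<\tau\}$ and is constant once $T_\al=\tau$. This follows by transfinite
induction. At a successor ordinal use \eqref{one} and \eqref{doob}. At a limit
ordinal $\beta$ let $Y_\beta$ be the a.s. limit of $Y_\al$, $\al\uparrow\beta$.
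If $f$ is continuous, this limit is $(f/h)(X_\beta)$ on $\{T_\beta<\tau\}$. In
the other case of A2) that event is empty, since infinitely many steps cannot
accumulate in $D$.

Let $L_1,L_2$ be the terminal values of the two martingales. As there is no
final step, $L_i$ is the limit of $f/h$ along the $i$-th walk as
$T_\al\uparrow\tau$. Moreover
\[
f(x_0)=h(x_0)\E^h_{x_0}L_1,\qquad
\sigma_{x_0,\varrho}(f)=h(x_0)\E^h_{x_0}L_2 .
\]
It suffices to show that $L_1=L_2$ a.s. Then $f$ has the mean value property on
all spheres, and so it is harmonic.

Suppose not. Replacing $f$ by $-f$ if necessary, we find $a\in\R$ with
$P^h_{x_0}(L_1>a>L_2)>0$. Put $E_1:=\{f>ah\}$ and $E_2:=D\setminus E_1$. Let
$S_n\uparrow\tau$ be the exit times from an exhaustion of $D$ by relatively
compact open sets. Let $\Lambda_n$ be the event that after time $S_n$ all
points of the $i$-th walk lie in $E_i$, for $i=1,2$. These events increase to
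an event $\Lambda$ of positive probability. By martingale convergence,
$P^h_{x_0}(\Lambda_n|\mathcal F_{S_n})\to1_\Lambda$.

Fix $\eps>0$ and apply the strong Markov property at a suitable $S_n$. We obtain
a point $z_0\in D$ and balls $B_1,B_2\ni z_0$, with closures in $D$, such that
\begin{equation}\label{stay}
Q^h_{\omega_i}(X_\al\notin E_i\text{ for some }\al)\le\eps h(z_0),\qquad i=1,2.
\end{equation}
Here $B_i$ is the ball in use by the $i$-th walk at time $S_n$, and $\omega_i$
is its harmonic measure seen from $z_0$. We shall show that \eqref{stay} is
impossible for some $\eps$ depending only on $d$.

\subsection{Both walks visit every region near the boundary}
Let $v_i=G\omega_i$. It is bounded, and it equals $G(z_0,\cdot)$ outside $\bar B_i$.
Let $8R_0=\dist(B_1\cup B_2,D^c)$, and let $m>0$ be a lower bound for $v_1,v_2$
on the compact set $\{\rho\ge R_0/2\}$.

Apply Proposition \ref{prophopf} at a point $y$ with small $\rho(y)$. If
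$\iota=1$, then \eqref{hopf} and the Harnack inequality in $B(y,\rho(y))$ give
$v_i(y)\ge cm\rho(y)/R_0$. So the last term of \eqref{eqhopf} is $o(v_i(y))$,
uniformly as $\rho(y)\to0$. Consequently, for a.e. $y$ close enough to
$\partial D$,
\begin{equation}\label{small}
\int_{\{|x_b-y|<K_0\rho(y)\}}g_b(y)\,\mu_{\omega_i}(db)\ge\frac{c_0}2G(z_0,y).
\end{equation}

Fix a sufficiently small $s>0$, and let $\rho(z)=s$. Put $Z=Z_{2K_0}(z)$. Let
$\la_i'$ be the distribution, under $P_{\omega_i}$, of the first point $X_\al$
that lies in $Z$. By the strong Markov property
$\mu_{\la_i'}\le\mu_{\omega_i}$, with equality on the balls centred in $Z$.
Also $G\la_i'\le v_i$.

If $y\in B(z,s/2)$, then by \eqref{seg} every ball contributing to
\eqref{small} is centred in $Z$. Integrating \eqref{small} over $B(z,s/2)$ gives
\[
cs^dG(z_0,z)\le\int_{B(z,s/2)}G\la_i'\,dy\le Cs^2\la_i'(D).
\]
By the Harnack inequality $G\la_i'\le v_i\le CG(z_0,z)$ on $\bar Z$. By the
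maximum principle for potentials, $G\la_i'\le CG(z_0,z)$ on all of $D$. Thus the
measures $\la_i'/(s^{d-2}G(z_0,z))$ satisfy the assumptions of Theorem
\ref{minor} with some $K=K(d)$. Since $E_1\cap E_2=\emptyset$, we conclude that
\begin{equation}\label{bad}
\sum_{i=1}^2\int_{\{r_b\le K's\}}\hs_b\big(Z_{K'}(z)\setminus E_i\big)\,
\mu_{\omega_i}(db)\ge\eta s^dG(z_0,z),
\end{equation}
where $K'$ and $\eta$ depend only on $d$.

\subsection{Conclusion of the proof of Theorem \ref{main}}
The balayage of $h$ on the compact set $\{\rho\ge s\}$ is a potential
$G\varpi\le h$. The measure $\varpi$ is carried by $\{\rho=s\}$, and
$G\varpi(z_0)=h(z_0)$. Put
\[
\Psi(b,w):=s^{-d}m_b1_{\{r_b\le K's\}}\,\varpi\{z:w\in Z_{K'}(z)\}.
\]
Integrating \eqref{bad} against $s^{-d}\varpi(dz)$ we get
\begin{equation}\label{bad2}
\sum_{i=1}^2\E_{\omega_i}\sum_\al\Psi(b_\al,X_{\al+1})
1_{\{X_{\al+1}\notin E_i\}}\ge\eta h(z_0).
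\end{equation}
We claim that
\begin{equation}\label{psi}
\Psi(b,w)\le Ch(w),\qquad \E_x\sum_\al\Psi(b_\al,X_{\al+1})\le Ch(x).
\end{equation}
The first bound follows from \eqref{Glow}, which gives $\Psi(b,w)\le CG\varpi(w)$.

For the second, fix $z$ with $\rho(z)=s$. A step of radius at most $K's$ that
ends in $Z_{K'}(z)$ starts in $Z_{2K'}(z)$, by \eqref{seg}. The probability that
$W$ hits the latter set is at most $Cs^{d-2}G(x,z)$, by \eqref{Glow}. Once it
has done so, the expected sum of $m_{b_\al}$ over the steps that have radius at
most $K's$ and start in this set is bounded by the expected time spent in
$B(z,3K's)$. This is at most $Cs^2$. Integration against $s^{-d}\varpi(dz)$
proves the claim.

Now let $\beta$ be the first index with $X_{\beta+1}\notin E_i$. Apply the first
bound in \eqref{psi} to the step $\beta$, and the second to all later steps. By
\eqref{doob} and \eqref{stay}, the $i$-th term of \eqref{bad2} is at most
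\[
C\,\E_{\omega_i}\big[h(X_{\beta+1});\,\beta\text{ exists}\big]\le C\eps h(z_0).
\]
Hence $\eta\le2C\eps$, which is false for small $\eps$. \qed

\section{Proof of the Hopf type estimate}\label{sec4}

By translation and scaling let $y=0$ and $\rho(0)=1$. Write $\Phi=G(\cdot,0)$.

\subsection{Directions of large balls}
For $s\ge1$ define
\[
\Theta(s):=\{n:|n|=1,\ B(sn,s)\subset D\},\qquad
\theta(s):=\max_{n,n'\in\Theta(s)}\sin\angle(n,n'),
\]
with $\theta(s)=0$ if $\Theta(s)$ is empty. The sets $\Theta(s)$ are compact and
decrease with $s$. Let $0\in b$, $\bar b\subset D$, $|x_b|\ge1$, and put
$n_b=x_b/|x_b|$. Then
\begin{equation}\label{ball}
n_b\in\Theta(s)\ \text{ for }s\le|x_b|,\qquad |x_b|<r_b<|x_b|+1,\qquad
g_b(0)\le Cr_b^{1-d}.
\end{equation}
For $n\in\Theta(s)$ we have
\begin{equation}\label{pois}
\Phi(w)\ge c\,|w|^{-d}\Big(w\cdot n-\frac{|w|^2}{2s}\Big),\qquad
w\in B(sn,s),\ |w|\ge\tfrac12 .
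\end{equation}
This follows from the maximum principle. The right side is harmonic, vanishes
on $\partial B(sn,s)\setminus\{0\}$ and is bounded on $\{|w|=\frac12\}$, where
$\Phi\ge c$.

Put $s_j:=(3/2)^j$ and $a_j:=\max\{\theta(s_j),s_j^{-1/4}\}$. The sequence
$(a_j)$ is non-increasing. A ball $b\ni0$ is of \emph{class} $j$ if
$s_j\le|x_b|<s_{j+1}$. Let $F_j(\la)$ be the integral of $g_b(0)$ over the balls
of class $j$ with respect to $\mu_\la$.

\subsection{Balls centred in a thin cone}

\begin{lemma}\label{cone}
Let $d\ge4$ and $a_j\le1/8$. Then $F_j(\la)\le Ca_j\|G\la\|_\infty/s_j$. If
$|x-s_jn|\ge\frac34s_j$ for $\la$-a.e. $x$ and all $n\in\Theta(s_j)$, then also
\[
F_j(\la)\le C_1a_j\,G\la(0),\qquad C_1=C_1(d).
\]
\end{lemma}

\begin{proof}
Write $s=s_j$ and $a=a_j$. The set $\Theta(s)$ is covered by at most two sets
$\{n':|n'-n|\le2a\}$ with $n\in\Theta(s)$. Fix such an $n$. Let $b$ be of class
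$j$ with $|n_b-n|\le2a$. For $|x_b|-as\le t\le|x_b|$ the point $tn$ is within
distance $4as\le r_b/2$ of $x_b$. Hence
\[
\int_{s/2}^{3s/2}g_b(tn)\,dt\ge c(as)^{3-d}.
\]
Together with \eqref{ball} this gives
$g_b(0)\le Ca^{d-3}s^{-2}\int_{s/2}^{3s/2}g_b(tn)\,dt$. Since $d\ge4$, we have
$a^{d-3}\le a$. By \eqref{dec}, these balls contribute to $F_j(\la)$ at most
\[
Cas^{-1}\sup_{s/2\le t\le3s/2}G\la(tn).
\]
This proves the first bound.

Let $|x-sn|\ge\frac34s$. The Harnack inequality gives $G(x,tn)\le CG(x,sn)$ for
the above $t$. On the sphere $|x-sn|=\frac34s$ we have $G(x,sn)\le Cs^{2-d}$,
and $\Phi(x)\ge cs^{1-d}$ by \eqref{pois}. By the domination principle,
$G(x,sn)\le Cs\Phi(x)$ outside this sphere as well. So the supremum above is at
most $Cs\,G\la(0)$.
\end{proof}

Fix $\delta:=\min\{1/8,1/(4C_1)\}$ and $K_0:=s_{j_0}$. Here $j_0=j_0(d)$ is
large; in particular $\sum_{j\ge j_0}s_j^{-1/4}\le\delta/2$. Let $k$ be the least
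index such that $\sum_{j=j_0}^ka_j>\delta$, with $k=\infty$ if there is none. Put
\[
F'(\la):=\sum_{j_0\le j<k}F_j(\la),\qquad F''(\la):=\sum_{j\ge k}F_j(\la).
\]
The left side of \eqref{eqhopf} is $H:=v(0)-F'(\la)-F''(\la)\ge0$.

For $j_0\le j<k$ with $s_j<R_0$ we use the second bound of Lemma \ref{cone}. If
$s_j\ge R_0$, then class $j$ is empty unless $\iota=1$. For such $j<k$
monotonicity gives $a_j\le\delta/(j-j_0+1)\le C/\log(R_0/K_0)$, and we use the
first bound. Thus
\begin{equation}\label{Fprime}
F'(\la)\le\frac14v(0)+\frac{\iota\,C\|v\|_\infty}{R_0\log(R_0/K_0)}.
\end{equation}
We shall prove that
\begin{equation}\label{Fsec}
F''(\la)\le CH.
\end{equation}
Then $v(0)-F'(\la)=H+F''(\la)\le CH$, and \eqref{eqhopf} follows from
\eqref{Fprime}.

\subsection{The proof of \eqref{Fsec}}
We may assume $k<\infty$. Let $b$ be of class at least $k$, and let $e=n_b$.
Define
\[
\Sigma(b):=\big\{w\in\partial b:\ |w|\le2\sqrt{s_k},\ \ |w\cdot e|\le|w|/4,\ \
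\Phi(w)\ge c_1s_k^{1/4-d/2}\big\}.
\]
We claim that, for a suitable $c_1=c_1(d)>0$,
\begin{equation}\label{gain}
\int_{\Sigma(b)}\Phi\,d\sigma_b\ge c\,g_b(0).
\end{equation}

Let $J$ be the set of $j\in[j_0,k]$ with $a_j=\theta(s_j)$. Then
$\sum_{j\in J}a_j\ge\delta/2$. Fix $j\in J$. We have $e\in\Theta(s_j)$, and the
sine of the angle is a metric on lines. So there is $n\in\Theta(s_j)$ such that
$n':=n-(n\cdot e)e$ satisfies $|n'|\ge a_j/2$. Consider
\[
\Sigma_j:=\big\{w\in\partial b:\ \sqrt{s_j}\le|w|<\sqrt{s_{j+1}},\ \
w\cdot n'\ge|w||n'|/2\big\}.
\]
On $\partial b$ we have $2|x_b|\,w\cdot e=|w|^2+|x_b|^2-r_b^2$. By \eqref{ball},
this gives $|w\cdot e|\le3$ on $\Sigma_j$. There also $a_j|w|\ge s_j^{1/4}\ge32$,
so
\[
w\cdot n-\frac{|w|^2}{2s_j}\ge\frac{a_j|w|}4-4\ge\frac{a_j|w|}8 .
\]
Hence $w\in B(s_jn,s_j)$, and \eqref{pois} yields
$\Phi(w)\ge ca_js_j^{(1-d)/2}\ge cs_k^{1/4-d/2}$. Thus
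$\Sigma_j\subset\Sigma(b)$ if $c_1$ is small.

The sphere $\partial b$ passes within distance $1$ of the origin, with normal
$e$ at the nearest point. Since $\sqrt{s_j}$ is large and $r_b\ge s_j$, we have
$\sigma_b(\Sigma_j)\ge c(\sqrt{s_j}/r_b)^{d-1}$. Therefore
\[
\int_{\Sigma_j}\Phi\,d\sigma_b\ge ca_jr_b^{1-d}\ge ca_jg_b(0).
\]
The sets $\Sigma_j$ are disjoint, and summation over $J$ proves \eqref{gain}.

Next, start the $\Phi$-process at $w\in\Sigma(b)$. By \eqref{doob} and
$\Phi\le\Gamma$, it leaves $B(0,s_k)$ with probability at most
\[
Cs_k^{2-d}/\Phi(w)\le Cs_k^{7/4-d/2}\le1/4,
\]
because $d\ge4$ and $j_0$ is large. Let $j_0\le j<k$ and $n\in\Theta(s_j)$. Then
$\sin\angle(n,e)\le\delta$, so $|w\cdot n|\le|w|/2$. Consequently
$|w-s_jn|\ge\frac34s_j$. By Lemma \ref{cone} and \eqref{final}, the probability
of a final ball with class in $[j_0,k)$ is $F'(\delta_w)/\Phi(w)\le1/4$.

Let $\Lambda$ be the event that the path stays in $B(0,s_k)$ and that the walk
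has no final ball of class at least $j_0$. A ball of class at least $k$ is
centred outside $B(0,s_k)$. So we have shown that $P^\Phi_w(\Lambda)\ge1/2$.

Finally, let $\Lambda_\al$ be the event that $b_\al$ has class at least $k$, that
$X_{\al+1}\in\Sigma(b_\al)$, and that the path after $T_{\al+1}$ belongs to
$\Lambda$. These events are disjoint, since on $\Lambda_\al$ the ball $b_\al$ is
the last one of class at least $k$. On each of them there is no final ball of
class at least $j_0$. The total mass of $Q^\Phi_\la$ is $v(0)$. So \eqref{final},
\eqref{doob} and \eqref{gain} give
\[
H\ge\sum_\al Q^\Phi_\la(\Lambda_\al)
\ge\frac12\int_{\{\text{class}\,\ge k\}}\int_{\Sigma(b)}\Phi\,d\sigma_b\,\mu_\la(db)
\ge cF''(\la).
\]
This proves \eqref{Fsec} and Proposition \ref{prophopf}. \qed

\section{Crossing spheres and the minorization}\label{sec5}

Sections \ref{s51} and \ref{s52} are valid for all $d\ge3$. We write
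$x,r,m,g,\sigma,\hs$ for the objects attached to a ball $b$, and add primes for
$b'$. A Borel measure $\mu$ on balls is called \emph{$(K,R)$-admissible} if it is
carried by the balls contained in a fixed ball of radius $R$, and
$\int g_b\,\mu(db)\le K$ everywhere. In that case $\int m_b\,\mu(db)\le CKR^d$.

\subsection{Square integrability}\label{s51}

\begin{lemma}\label{L2}
If $\mu$ is $(K,R)$-admissible, then $\nu:=\int\hs_b\,\mu(db)$ has a density, and
$\|\nu\|_2\le CKR^{d/2}$.
\end{lemma}

\begin{proof}
By monotone convergence we may assume that all radii exceed some $r_0>0$. Then
$\mu$ is finite.

Let $r'\le r$. Take independent uniform points on the spheres of radii $r$ and
$r'$ about the origin. The cosine of the angle $\varphi$ between them has
density $C(1-t^2)^{(d-3)/2}$. So their difference has the density
\[
p(w)=C\,\frac{(\sin\varphi)^{d-3}}{rr'|w|^{d-2}},\qquad r-r'<|w|<r+r',
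\]
where $|w|^2=r^2+r'^2-2rr'\cos\varphi$. As $r\sin\varphi\le|w|$, we get
$p(w)\le Cr^{2-d}/(r'|w|)$.

Let $\phi_\eps$ be a radial mollifier and $\ell=|x-x'|$. The function $1/|w|$ is
superharmonic, so
\[
\langle\sigma*\phi_\eps,\sigma'*\phi_\eps\rangle
=(p*\phi_\eps*\phi_\eps)(x-x')\le Cr^{2-d}/(r'\ell).
\]
The left side vanishes for small $\eps$ unless the spheres meet. The function
$1/\ell$ is $\mu\otimes\mu$-integrable, because $\ell^{2-d}\le Cg(x')$ for
$\ell\le r_0/2$. Letting $\eps\to0$ we find that $\nu\in L^2$ and
\[
\|\nu\|_2^2\le C\iint_{\{r'\le r,\ \partial b\cap\partial b'\ne\emptyset\}}
\frac{r^{4-d}r'}{\ell}\,\mu(db)\mu(db')<\infty .
\]

If $\ell\le r/2$, then $r'\ge r/2$, and the integrand is at most $Cm'g(x')$. If
$\ell>r/2$, it is at most $2r^{3-d}r'\le Cr'^{\,2-d}\hs(2b')$, since $2b'$ contains
a ball of radius $r'$ centred on $\partial b$. The integral over $b$ is therefore
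at most
\[
CKm'+Cr'^{\,2-d}\nu(2b')\le CKm'+C\langle g',M\nu\rangle .
\]
Integrating over $b'$ and using the maximal theorem, we obtain
$\|\nu\|_2^2\le CK^2R^d+CKR^{d/2}\|\nu\|_2$. The lemma follows.
\end{proof}

\subsection{Crossings produce a common minorant}\label{s52}
For $r'\le r$ define the \emph{crossing weight}
\[
\chi(b,b')=\chi(b',b):=\hs(g').
\]
By symmetry this is unambiguous when $r=r'$.

\begin{lemma}\label{two}
{\rm(i)} If $\chi(b,b')>0$, then $\partial b\cap\partial b'$ is a
$(d-2)$-dimensional sphere of some radius $q>0$, and
$\chi(b,b')\le C(rr')^{3-d}q^{d-2}$.

{\rm(ii)} For any two balls,
\[
\hs(g')\le\chi(b,b')+1_{\{r<r'\}}\langle g,g'\rangle .
\]
\end{lemma}

\begin{proof}
(i) Let $r'\le r$. The set $\partial b\cap b'$ is a non-empty cap, smaller than a
hemisphere, with rim $\partial b\cap\partial b'$. Its diameter is at most $2q$,
and $q\le r'$. If $q\le r'/4$, then $g'\le Cr'^{\,2-d}$ on the cap. If $q>r'/4$,
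the bound $\sigma(B(x',t))\le C(t/r)^{d-1}$ gives $\sigma(g')\le Cr'r^{1-d}$. In
both cases $\sigma(g')\le Cq^{d-1}r^{1-d}r'^{\,2-d}$, which implies (i).

(ii) Only the case $r<r'$ needs proof. Write $g'=U-V$, where
$U=\Gamma(\cdot-x')$ and $V=\Gamma\sigma'$ are superharmonic. The measure
$g\,dy/m$ is a mixture of the measures $\sigma_{x,t}$ with $t<r$. Hence
$\hs(U)\le\langle g,U\rangle$ and $\langle g,V\rangle\le mV(x)$. It follows that
\[
\hs(g')\le\langle g,g'\rangle+m\big(V(x)-\sigma(V)\big)
=\langle g,g'\rangle+m\,\sigma'(g).
\]
Finally $m\,\sigma'(g)\le\hs'(g)=\chi(b,b')$.
\end{proof}

\begin{lemma}\label{overlap}
Given $K,R,\delta>0$ there is $\eta>0$ with the following property. Let
$\mu_1,\mu_2$ be $(K,R)$-admissible, and $\nu_i=\int\hs_b\,\mu_i(db)$. Let
$\mathcal P$ be a Borel set of pairs with
$\iint_{\mathcal P}\chi\,d\mu_1d\mu_2\ge\delta$. Suppose that
$\partial b\cap\partial b'\subset Z\cup N$ for all $(b,b')\in\mathcal P$, where
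$Z,N$ are Borel sets and $N$ has Lebesgue measure at most $\eta$. Then
$\int_Z\min\{\nu_1,\nu_2\}\,dy\ge\eta$.
\end{lemma}

\begin{proof}
Let $\pi_{b,b'}$ be the uniform measure on $\partial b\cap\partial b'$ of total mass
$\chi(b,b')$. Put $\Pi:=\iint_{\mathcal P}\pi_{b,b'}\,d\mu_1d\mu_2$. We estimate
$\Pi(B)$ for a ball $B$ of radius $t$.

Suppose $r,r'\ge t$ and $\pi_{b,b'}(B)>0$. Both spheres then meet $B$, and Lemma
\ref{two}(i) gives
\begin{equation}\label{rim}
\pi_{b,b'}(B)\le C(rr')^{3-d}t^{d-2}\le Ct^{-d}\hs(2B)\hs'(2B).
\end{equation}
Suppose next that $r'\le r$, $r'<t$ and $\pi_{b,b'}(B)>0$. Then $b'\subset3B$, so
$\pi_{b,b'}(B)\le\hs(1_{3B}\,g')$. Such pairs contribute at most $K\nu_1(3B)$. The
symmetric case contributes at most $K\nu_2(3B)$.

Thus $\Pi$ is finite and
\[
M\Pi\le C(K+M\nu_1)(K+M\nu_2).
\]
By Lemma \ref{L2} the right side is locally integrable, so $\Pi$ has a density
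$F$. Restrict for a moment to pairs with both radii at least $r_0$. For them
\eqref{rim} holds whenever $t\le r_0$, and Lebesgue's differentiation theorem
bounds the corresponding density by $C\nu_1\nu_2$. Letting $r_0\to0$ gives
$F\le C\nu_1\nu_2$ a.e.

Stein's reverse weak type inequality \cite{St} states that, for $0\le F\in L^1$
and $t>0$,
\[
|\{MF>ct\}|\ge\frac ct\int_{\{F>t\}}F\,dy .
\]
Integration over $t>1$ yields
\[
\int F\log^+F\,dy\le C\int_{\{MF>c\}}MF\,dy\le C_{K,R}.
\]
In the last step we used $|\{MF>c\}|\le C\|F\|_1$, the bound on $M\Pi$ and Lemma
\ref{L2}.

Choose $L=L(d,K,R,\delta)$ so that $\int_{\{F>L\}}F\,dy\le\delta/4$. If
$\eta\le\delta/(4L)$, then
\begin{align*}
\frac\delta2&\le\int_Z\min\{F,L\}\,dy\le\int_Z(CL\nu_1\nu_2)^{1/2}dy\\
&\le\Big(CL\int(\nu_1+\nu_2)\,dy\Big)^{1/2}
\Big(\int_Z\min\{\nu_1,\nu_2\}\,dy\Big)^{1/2}.
\end{align*}
The first factor is bounded in terms of $d,K,R,\delta$, and the lemma follows.
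\end{proof}

\subsection{Proof of Theorem \ref{minor}}
By scaling let $s=1$. Write $\mu_i=\mu_{\la_i}$, $u_i=u_{\la_i}$ and
$v_i=G\la_i$. Choose $\xi\in\partial D$ with $|\xi-z|=1$. The functions $v_i$ are
harmonic in $D\cap B(\xi,1/K)$.

\subsubsection*{Step 1: small balls}
For small $t>0$ let $V$ be the ball of radius $t/2$ about $\xi+t(z-\xi)$. On $V$
we have $t/2\le\rho\le3t/2$. By \eqref{Glow} and \eqref{hopf}, $v_i\ge c_Kt$ on
$V$. Let
\[
\mathfrak S:=\{b:\ \bar b\subset D,\ b\cap V\ne\emptyset,\ r_b\le2K_0t\}.
\]
Apply Proposition \ref{prophopf} at $y\in V$ with $R_0=1/(8K)$. Its error term is
at most $C_Kt/\log(1/t)$ for small $t$. We can therefore fix $t=t(d,K)$ so that
$\int_{\mathfrak S}g_b\,\mu_i(db)\ge c_Kt$ a.e. on $V$, and so that the closures of
all $b\in\mathfrak S$ lie in $B(\xi,1/K)$. Consequently
\begin{equation}\label{lower}
\iint_{\mathfrak S\times\mathfrak S}\langle g,g'\rangle\,\mu_1(db)\mu_2(db')
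\ge4\delta,\qquad \delta=\delta(d,K)>0 .
\end{equation}

\subsubsection*{Step 2: very large balls}
For $R\ge10$ put $u_i^R:=\int_{\{r_b>R\}}g_b\,\mu_i(db)$. If $w\in B(\xi,1)\cap b$
and $r_b>R$, then $\dist(w,\partial b)\le1$, so $g_b(w)\le Cr_b^{1-d}$. Since
$u_i\le K$, the balls that meet $B(\xi,1)$ and have $2^j\le r_b<2^{j+1}$,
$j\ge0$, carry $\mu_i$-mass at most $CK2^{j(d-2)}$. Hence
\begin{equation}\label{huge}
u_i^R\le CK/R\quad\text{on }B(\xi,1).
\end{equation}
Let $\mathfrak B$ be the family of balls with $r_b\le R$ that meet $B(\xi,1)$. The
restrictions of $\mu_1,\mu_2$ to $\mathfrak B$ are $(K,3R)$-admissible. Let
$\nu_1,\nu_2$ be the corresponding measures from Lemma \ref{L2}.

\subsubsection*{Step 3: counting crossings}
We have $u_2=v_2$ a.e. in $D$, and $\nu_1$ is absolutely continuous. So
$\hs(u_2)=\hs(v_2)$ for $\mu_1$-a.e. $b\in\mathfrak S$. As $v_2$ is harmonic near
$\bar b$, for such $b$
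\[
\int\langle g,g'\rangle\,\mu_2(db')=\langle g,v_2\rangle=\hs(v_2)
=\int\hs(g')\,\mu_2(db').
\]
Apply Lemma \ref{two}(ii) to the balls with $r'\le R$ on the right. Then subtract
the finite quantity $\int_{\{r'>r\}}\langle g,g'\rangle\,\mu_2(db')$ from both sides.
This gives
\[
\int_{\{r'\le r\}}\langle g,g'\rangle\,\mu_2(db')
\le\int_{\mathfrak B}\chi(b,b')\,\mu_2(db')+\hs(u_2^R).
\]
Integrate over $b\in\mathfrak S$, and add the same inequality with the two walks
interchanged. Let $\mathcal P$ be the set of pairs in
$\mathfrak B\times\mathfrak B$ with at least one member in $\mathfrak S$. By
\eqref{lower} and \eqref{huge},
\[
4\delta\le2\iint_{\mathcal P}\chi\,d\mu_1d\mu_2+CK^2/R .
\]
Fix $R=R(d,K)$ so that $\iint_{\mathcal P}\chi\,d\mu_1d\mu_2\ge\delta$. Let $\eta$
be the constant of Lemma \ref{overlap} for $K$, $3R$ and $\delta$.

\subsubsection*{Step 4: location of the crossings}
Put $\ell=t/8$ and take $\kappa<t/32$. Let $N$ be the set of $w\in B(\xi,1)$ such
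that $\rho(w)\le\kappa$ and $B(w+\ell n,\ell)\subset D$ for some unit vector $n$.

Cover the unit sphere by finitely many caps $\{n:n\cdot e_j\ge3/4\}$, and let $N_j$
be the corresponding parts of $N$. These are Borel sets. For $w\in N_j$ and
$0<a\le\ell$ we have $\rho(w+ae_j)\ge a/4$. So a segment of length $\ell$ parallel
to $e_j$ meets $N_j$ in a set of diameter at most $4\kappa$. By Fubini's theorem
$|N|\le C\kappa/\ell$. Fix $\kappa=\kappa(d,K)$ so that $|N|\le\eta$.

Let $b\in\mathfrak S$ and $w\in\partial b$. If $r_b<\ell$, then $\rho(w)\ge t/4$.
Hence $\rho(w)\le\kappa$ implies $w\in N$. If $\rho(w)>\kappa$, join $w$ to $x_b$,
then to a point of $b\cap V$, to the centre of $V$, and to $z$. By \eqref{seg} we
have $\rho\ge\kappa/2$ along this path, which lies in $B(z,2)$. So
$w\in Z_{K'}(z)$ for $K':=\max\{R,3/\kappa\}$.

Lemma \ref{overlap} with $Z=Z_{K'}(z)$ now shows that
$1_Z\min\{\nu_1,\nu_2\}\,dy$ is the required minorant. \qed

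\section{Failure of the theorem in dimension three}\label{sec6}

\begin{theorem}\label{counter}
There exist a bounded $C^1$ domain $D\subset\R^3$, whose boundary is smooth except
at one point, and a function $f\in C^\infty(D)$ that satisfies the one-sphere
condition and {\rm A1)} but is not harmonic.
\end{theorem}

Write $x=(x',x_3)$ and $e=(0,0,1)$. Put $P(x):=x_3/|x|^3$. Let
$\vartheta(t):=(\log t)^{-2}$ for $0<t<1$, with $\vartheta(0)=0$.

\subsection{The domain and the harmonic majorant}
For a large integer $j_1$ put
\[
\Omega:=\{x:\ |x|<2^{-j_1},\ x_3>-|x'|\vartheta(|x'|)\}.
\]
Near the origin $\partial\Omega$ is a $C^1$ graph. Let $D\subset\Omega$ be a domain
that coincides with $\Omega$ near the origin and has smooth boundary elsewhere.

\begin{lemma}\label{maj}
There is a positive harmonic function $h$ on $\Omega$ with $|P|\le h$.
\end{lemma}

\begin{proof}
The function $h_0(x):=\sum_{j\ge j_1}j^{-2}P(x+2^{-j}e)$ is harmonic in $\Omega$,
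and positive where $x_3\ge0$. Let $x\in\Omega$ with $x_3<0$. Then
$|x_3|\le|x|\vartheta(|x|)\le|x|/4$.

The term with $|x|/2<2^{-j}\le|x|$ is at least
$j^{-2}/(32|x|^2)\ge c_2|P(x)|$, where $c_2>0$ is an absolute constant. For every
$j$ we have $P(x+2^{-j}e)\ge-|x_3|/|x'|^3\ge-8|P(x)|$. So
$h_0(x)\ge\frac12c_2|P(x)|$ if $j_1$ is large. Take $h=P+4h_0/c_2$.
\end{proof}

\subsection{The function}
Let $k_0$ be a large even integer. For $k\ge k_0$ put
\begin{gather*}
t_k:=e^{-k^3},\qquad \theta_k:=k^{-7},\qquad p_k:=2-k^{-1/2},\\
\mathcal C_k:=\big\{w:\ 10t_{k+1}\le|w|\le t_k/10,\ \
\big|w/|w|-e\big|\le\theta_k\big\}\subset D .
\end{gather*}
The integral of $w_3|w|^{-4}$ over $\mathcal C_k$ is comparable to
$k^2\theta_k^2$. So we can choose smooth functions $q_k\ge0$, supported in
$\mathcal C_k$, such that
\[
\int w_3\,q_k(w)\,dw=p_k,\qquad q_k(w)\le Ck^{-2}\theta_k^{-2}|w|^{-4}.
\]
For every $x\ne0$ the shell $S_x:=\{|x|/2\le|w|\le2|x|\}$ meets at most one
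$\mathcal C_k$. The intersection lies in a cylinder of radius $2\theta_k|x|$ and
length $2|x|$. Therefore
\begin{equation}\label{shell}
\int_{S_x}|w|\,q_k\,dw\le\frac C{k^2},\qquad
\int_{S_x}\frac{q_k(w)}{|x-w|}\,dw\le\frac{C\log k}{k^2|x|^2}.
\end{equation}

With $w^*:=(w',-w_3)$ let
\[
H(x,w):=\frac1{|x-w|}-\frac1{|x-w^*|}
=\frac{4x_3w_3}{|x-w||x-w^*|(|x-w|+|x-w^*|)},
\]
and define
\[
f(x):=\lim_{n\to\infty}\sum_{k=k_0}^{2n+1}(-1)^k\int H(x,w)q_k(w)\,dw .
\]
For $|w|\le|x|/2$ we have
\begin{equation}\label{dip}
H(x,w)=2w_3P(x)\big(1+O(|w|/|x|)\big).
\end{equation}
Since $\sum_k|p_{k+1}-p_k|<\infty$, the limit exists locally uniformly on
$\R^3\setminus\{0\}$. The reflected sets $\mathcal C_k^*$ lie outside $D$. So $f$
is smooth in $D$, and there
\[
-\Delta f=4\pi\sum_k(-1)^kq_k\not\equiv0 .
\]

We check that $|f|\le C|P|$. As $f$ is odd in $x_3$, assume $x_3>0$, and split the
integrals into three regions.
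\begin{itemize}
\item On $\{|w|<|x|/2\}$ use \eqref{dip}. The main term contributes $O(P(x))$,
because the alternating sums of the $p_k$ are bounded. The error terms sum
geometrically, by the first bound in \eqref{shell}.
\item On $\{|w|>2|x|\}$ we have $H(x,w)\le C|w|P(x)(|x|/|w|)^3$, which again sums
geometrically.
\item On $S_x$ use the second bound in \eqref{shell} if $x_3\ge|x|/2$. Otherwise
$|x-w|\ge c|x|$ on the support of $q_k$, so $H(x,w)\le C|w|P(x)$, and the first
bound applies.
\end{itemize}
By Lemma \ref{maj}, $f$ satisfies A1).

\subsection{Verification of the one-sphere condition}
Off $\bigcup_k\mathcal C_k$, which is closed in $D$, the function $f$ is harmonic
and any small radius will do. Fix $x\in\mathcal C_k$. Put $n=x/|x|$,
$r_*:=|x|-t_{k+2}$ and $b=B(x,r_*)$.

First we show that $\bar b\subset D$. For $w\in\bar b$ we have
$t_{k+2}\le|w|\le2|x|$ and $w\cdot n>0$. Hence $w_3>-\theta_k|w|$. For large $k$,
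$\theta_k\le\frac12\vartheta(t_{k+2}/2)$, since the right side is of order
$k^{-6}$. If $w_3<0$, then $|w'|\ge|w|/2$, and so
$\theta_k|w|\le|w'|\vartheta(|w'|)$. Thus $w\in\Omega$, and $w\in D$ when $k_0$ is
large.

For $0<r\le r_*$ the ball $B(x,r)$ meets no $\mathcal C_j$ other than
$\mathcal C_k$ and $\mathcal C_{k+1}$. Therefore
\[
\psi(r):=(-1)^k\big(f(x)-\sigma_{x,r}(f)\big)
=\int\Big(\frac1{|w-x|}-\frac1r\Big)^+(q_k-q_{k+1})(w)\,dw .
\]
The function $\psi$ is continuous, and $\psi(r)\ge0$ for small $r$. It remains to
show that $\psi(r_*)<0$.

For $w\in\mathcal C_k\cup\mathcal C_{k+1}$ with $|w|\le|x|/2$, Taylor's formula
gives
\[
\Big(\frac1{|w-x|}-\frac1{r_*}\Big)^+
=\frac{w_3}{|x|^2}
+\frac{|w|}{|x|^2}\,O\Big(\theta_k+\frac{|w|}{|x|}+\frac{t_{k+2}}{|w|}\Big).
\]
This range contains all of $\mathcal C_{k+1}$, and $|w|\ge t_{k+2}$ on it. By the
first bound in \eqref{shell}, the error terms contribute $O(k^{-2}|x|^{-2})$. The
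rest of $b$ lies in $S_x$, where we use the second bound in \eqref{shell}. Hence
\[
|x|^2\psi(r_*)\le p_k-p_{k+1}+\frac{C\log k}{k^2}
\le-\frac c{k^{3/2}}+\frac{C\log k}{k^2}<0
\]
if $k_0$ is large. So $\psi(r)=0$ for some $r\in(0,r_*)$. This proves Theorem
\ref{counter}. \qed

\appendix
\section{Supplement: comments on the hypotheses}

\subsection{Other radial means}
Let $f$ be continuous. Suppose that $f(x)=\int\sigma_{x,r}(f)\,\pi_x(dr)$ for some
probability measures $\pi_x$ on $(0,\rho(x))$. The continuous function
$r\mapsto\sigma_{x,r}(f)-f(x)$ must then vanish somewhere, so \eqref{one} holds.
For $d\ge4$, Theorem \ref{main} thus covers balls, shells of any thickness and
arbitrary radial weights. In particular it contains the continuous case of
\cite{HN1} in these dimensions. The same remark, applied to the examples of
\cite{HN3}, shows that A1) cannot be replaced by positivity of $f$.

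\subsection{Failure of irreducibility}\label{avoid}
Let $B$ be a ball of radius $a$ with $\overline{5B}\subset D$. Take
$r(x)<\dist(x,B)$ outside $\bar B$, and $r(x)=3a$ on $\partial B$. A walk started
outside $B$ never visits $B$. So its resolvent has no minorant that dominates the
Lebesgue measure. This is why Theorem \ref{minor} compares two resolvents with
each other.

\subsection{Dimension three}
The assumption $d\ge4$ was used only through Proposition \ref{prophopf}. Suppose
that $r\le\theta\rho$ for some $\theta<1$; the Borel selection in Section
\ref{sec2} can be made to respect this bound. Then every ball of the walk that
contains $y$ has radius at most $\theta\rho(y)/(1-\theta)$, and \eqref{eqhopf} is
trivial for $K_0=K_0(\theta)$. So Theorem \ref{main} holds for $d=3$ under this
extra condition, and the nearly tangent spheres in Theorem \ref{counter} cannot
be avoided.

Our example uses the slightly reentrant boundary at the origin. We do not decide
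whether a harmonically bounded counterexample exists in the unit ball of $\R^3$.

\end{document}
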